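# On the Fujiki constant of ten dimensional irreducible symplectic varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider irreducible symplectic tenfolds with $b_2\ge 7$ whose Beauville lattice contains a hyperbolic plane. Their Fujiki constants have the form $945c$ with $c$ an integer. We show that if $c>2$ is square-free, then the tenfold is a deformation of a generalized Kummer variety.

## Introduction

The Beauville form $q$ and the Fujiki constant $c_Y$ of an irreducible symplectic manifold $Y$ of dimension $2n$ satisfy $\int_Y\alpha^{2n}=c_Yq(\alpha)^n$. After the work of Beauville [Be] and Rapagnetta [Ra], they are known for every example. In dimension ten they are as follows, with $U$ the hyperbolic plane.

| $Y$ | $b_2$ | $c_Y$ | $(H^2(Y,\mathbb Z),q)$ |
|---|---|---|---|
| $K3^{[5]}$ | 23 | $945$ | $U^3\oplus E_8(-1)^2\oplus\langle-8\rangle$ |
| O'Grady's tenfold | 24 | $945$ | $U^3\oplus E_8(-1)^2\oplus A_2(-1)$ |
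| $\mathrm{Kum}_5$ | 7 | $945\cdot6$ | $U^3\oplus\langle-12\rangle$ |

The basic problem is whether this table is complete. Rapagnetta observed that each of O'Grady's examples shares its Fujiki constant with one of Beauville's. In particular, the Kummer constant does not determine the deformation type in dimension six. Under two hypotheses that hold for every known example, we prove that it does in dimension ten, and we exclude infinitely many other constants.

**Main Theorem.** *Let $Y$ be an irreducible symplectic tenfold with $b_2(Y)\ge7$ whose Beauville lattice contains $U$. Write $c_Y=945c$. If the integer $c$ is square-free and $c>2$, then $c=6$ and $Y$ is deformation equivalent to $\mathrm{Kum}_5$.*

This is not the full classification of tenfolds. We do not treat $c=1$, $c=2$, or constants with a square factor.

Debarre, Huybrechts, Macrì and Voisin characterized $K3^{[2]}$ by an intersection number [DHMV]. Fu, Wang and Zheng used the SYZ theorem [EM] to show that $b_2=23$ characterizes $K3^{[n]}$ for $n\ge10$ [FWZ]. They also proved this for $n=2,3$ [FWZ2]. Their method in high dimension is to restrict a Lagrangian fibration to lines, obtain a root system, and reconstruct a surface. The report [JS] develops similar ideas.

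In dimension ten the surface need not exist: O'Grady's tenfold gives the root system $E_6$ [JS, Example 11]. The evaluation maps and the cup product approach to root systems used below come from [FWZ]. To control the exceptional root systems we add an integrality theorem for the conormal varieties of evaluation maps, in the spirit of Krämer [Kr]. It also produces a Heisenberg group acting on the tenfold.

## 1. The Lagrangian fibration

Throughout, $Y$ is as in the Main Theorem. By surjectivity of the period map and the chamber structure of the positive cone [Hu, Ma, AV], $Y$ deforms to a very general projective $X$ such that
$$\operatorname{Pic}X=\mathbb ZL\oplus\mathbb ZM,\qquad q(L)=q(M)=0,\qquad q(L,M)=1,$$
and $L$ is nef. Put $T=(\operatorname{Pic}X)^\perp_{\mathbb Q}$ and $t=\dim T\ge5$. The Hodge group of $T$ is $SO(T)$.

By [EM] and the results recalled in [FWZ, §2.1], a multiple of $L$ defines a flat Lagrangian fibration $f:X\to B=\mathbb P^5$. Since $L^\perp\cap\operatorname{Pic}X=\mathbb ZL$, the inverse image of a prime divisor is irreducible. It is reduced by (F1) below. As $\chi(L)=6$, Kollár's torsion-freeness theorem forces $L$ to be trivial on the general fibre. Hence $L=f^*\mathcal O(1)$.

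Let $B^\circ$ be the locus of smooth fibres and $A\to B^\circ$ the abelian scheme of translations. Put $\Lambda=H_1(X_b,\mathbb Z)$, $V=\Lambda_{\mathbb Q}$ and $\mathbb V=R^1f_*\mathbb Q|_{B^\circ}$. By Fujiki's formula the polarization $\theta=M|_{X_b}$ has Pfaffian $c$, so its type is $(1,1,1,1,c)$. We use it to write $\Lambda\subset\Lambda^*\subset V$, and set
$$K=\Lambda^*/\Lambda=\bigoplus_{p\mid c}K_p,\qquad K_p\simeq\mathbb F_p^2 .$$

We use five facts from [FWZ, Lemma 2.2–Proposition 3.5]. That paper has the standing assumption $n\ge6$. The proofs of these particular statements use the dimension only through its Lemma 2.3, which is stated for $2n\ge8$.

**(F1)** The general fibre over a divisorial component $\Delta_i$ of the discriminant is reduced, of type I, II, III or IV. Let $g_i$ be the local monodromy and $\Lambda_i=\Lambda\cap(g_i-1)V$. The local models (see [HO] and the references in [FWZ, Lemma 2.2]) are as follows.

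* In type I the fibre is a cycle of $k_i$ $\mathbb P^1$-bundles over abelian fourfolds. Write $\Lambda_i=\mathbb Z\delta$ and $\theta(\Lambda,\delta)=e_i\mathbb Z$. Then $g_i=1+\frac{k_i}{e_i}\theta(\cdot,\delta)\delta$.
* In types II, III, IV it is a bundle, over an abelian fourfold, of Kodaira curves with $k_i=1,2,3$ components. Then $g_i$ rotates the rank two lattice $\Lambda_i$ with order $6,4,3$. Let $e_i$ be the degree of $\theta$ on $\Lambda_i$.

In all cases $H_1(X_b,\mathbb Z)=\Lambda/\Lambda_i$, and $e_i$ is the total $M$-degree of the $k_i$ rational curves. Each component of the singular locus is an abelian fourfold on which $\chi(M)=c/e_i$. Since $f^{-1}(\Delta_i)$ is irreducible, $k_i$ divides $e_i$.

**(F2)** The monodromy of $\Lambda$ is Zariski dense in $Sp(V)$.

**(F3)** For a general line $\ell$, let $j$ be the inclusion of $\ell^\circ=\ell\cap B^\circ$. Then $T=IH^1(B,\mathbb V)$ and $H^1(\ell,j_*\mathbb V)=T\oplus W$, with $W$ of type $(1,1)$. As $\ell$ moves, $W$ has finite monodromy group $G$, and it is absolutely irreducible if nonzero. Its dimension $r$ satisfies
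$$r+t+20=\sum_i\deg\Delta_i\cdot\operatorname{rk}\Lambda_i .$$
We give $W$ the positive definite form induced by $\theta$.

**(F4)** For general $x\in B$, let $D$ be the normal $G$-cover of the $\mathbb P^4$ of lines through $x$. It is irreducible, as is the restriction of any irreducible cover of the Grassmannian. A sufficiently divisible $s\in W$ defines sections of $A^\vee$ over lines. Their values at $x$ give a morphism $\mathrm{ev}_s:D\to A_x^\vee$, additive in $s$. For $s\ne0$ it is nonconstant, and $D/G_s$ is the normalized projective conormal variety of its image.

For $a\in V=H^1(A_x^\vee,\mathbb Q)$ put $a_s=\mathrm{ev}_s^*a$, extended linearly in $s$. Let $h$ be the hyperplane class on $D$. Products are taken on a resolution, and integrals are normalized by $\int h^4=1$.

**(F5)** The multiplicity space of $W$ in $IH^3(D)$ is a summand of the sum of $\mathbb V$ and a constant local system. Hence a $G$-equivariant linear function of $s\in W$ built from triple products $a_{s_1}b_{s_2}a'_{s_3}$ equals $h\,u(a,b,a')_s$, where $u:V^{\otimes3}\to V$ is $Sp(V)$-equivariant.

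Let $B^1$ be the union of $B^\circ$ and suitable dense open subsets of the $\Delta_i$. Let $\Lambda'\subset\Lambda$ be spanned by all $(g-1)\Lambda$, with $g$ in the monodromy group.

**Lemma 1.1.** *For every prime $p$ we have $\Lambda=\Lambda'+(\Lambda\cap p\Lambda^*)$. If $p$ divides no $k_i$, then it does not divide $[\Lambda:\Lambda']$.*

*Proof.* A character of $\Lambda$ killing all conjugates of the $\Lambda_i$ is a section of $R^1f_*\mathbb Q/\mathbb Z$ on $B^1$. Since $L$ is primitive, $f^*$ is injective on $H^2(B^1,\mathbb Q/\mathbb Z)$. So the section lifts to $H^1(X,\mathbb Q/\mathbb Z)=0$, and these conjugates generate $\Lambda$.

The index of $(g_i-1)\Lambda$ in $\Lambda_i$ divides $k_i$. If $p$ divides this index, then $p\mid e_i$ and $\Lambda_i\subset p\Lambda^*$. This is clear in type I. In types III and IV a nontrivial index makes $\Lambda_i$ an orthogonal summand of $\Lambda$. ∎

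## 2. A surface or an exceptional root system

For $W'\subset W$ put $\xi_{W'}(a,b)=\sum a_sb_s$, where $s$ runs over an orthonormal basis of $W'$. Then
$$\xi_W(a,b)=\theta(a,b)\,h.\tag{1}$$
Indeed, the left side is $G$-invariant, so it is a multiple of $h$. To find the multiple, blow up a general plane at $x$. The Leray spectral sequence identifies $IH^2$ of the blow-up, with coefficients in $\mathbb V$, with $IH^1$ of the pencil, with coefficients in $W$. The exceptional curve with coefficient $a$ corresponds to $s\mapsto a_s$, because the class of a section restricts on this curve to the class of $\mathrm{ev}_s$. The curve has square $-1$, which gives (1).

By (F2) there are numbers $m_j(s)\ge0$, for $1\le j\le4$, such that
$$|Gs|\int a^1_s\cdots a^{2j}_s\,h^{4-j}=m_j(s)\operatorname{Pf}\big(\theta(a^u,a^v)\big).\tag{2}$$
We have $m_j(s)>0$ exactly when $\dim\mathrm{ev}_s(D)\ge j$.

Let $P\subset P^+\subset W$ be the lattices of classes coming from $H^1(\ell^\circ,\Lambda)$ and $H^1(\ell^\circ,\Lambda^*)$ respectively.

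Suppose $\Delta_i$ is not a hyperplane. When $\ell$ becomes tangent to it, two punctures collide. A figure eight around them, with coefficient $y\in\Lambda_i\otimes\mathbb Q$, has square norm $2|\theta(y,g_iy)|$. The half twist $w_i\in G$ acts on these classes by $-g_i^{\pm1}$ and fixes their orthogonal complement. So they lie in $W$, and $w_i$ is a reflection in type I and a plane rotation of order $3,4,6$ in types II, III, IV.

Choose $(g_i-1)y=\delta/e_i$ in type I, and choose $y$ shortest in $\Lambda_i/e_i$ otherwise. This gives a class $\rho_i$ with
$$\rho_i\in P^+,\qquad e_i\rho_i\in P,\qquad |\rho_i|^2=\frac2{k_ie_i}\ \text{ in type I},\qquad|\rho_i|^2=\frac2{e_i}\ \text{ otherwise}.\tag{3}$$

**Theorem 2.1.** *One of the following holds.*

**(E)** *Every nonlinear $\Delta_i$ has $e_i=1$. The lattice $P$ contains a root system of type $D_4$, $E_6$, $E_7$ or $E_8$, with roots of square $2$, which spans $W$. Some root has $m_3\in\{1,2\}$.*

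**(S)** *There are a smooth projective surface $S$ and a morphism $\varphi:S\to B^\vee$, of degree one or two onto a nondegenerate surface $Z$ of degree $d$. Write $H^*(\cdot)^\epsilon$ for the whole cohomology if $\deg\varphi=1$, and for the anti-invariant part under the covering involution $\tau$ otherwise. Then:*

1. *The hyperplane sections $S_b$ satisfy $H^1(S_b)^\epsilon=\mathbb V_b\oplus H^1(S)^\epsilon$. Moreover $T\subset H^2(S)^\epsilon$, $h^{2,0}(S)^\epsilon=1$ and $H^1(S)^\epsilon(-1)\subset H^3(X)$.*
2. *$W_{\mathbb R}$ is spanned by vectors $u_y$, indexed by $y\in\varphi^{-1}(\ell^\perp)$. If $\deg\varphi=1$, they are the projections of an orthonormal basis of $\mathbb R^d$ to the sum zero hyperplane. Otherwise $u_{\tau y}=-u_y$, and they form an orthonormal basis up to signs. For $\varphi(y)\ne\varphi(y')$ we have $m_2(u_y-u_{y'})=2\deg\varphi$.*
3. *A component $\Delta_0$ is dual to $Z$, or to the edge of $Z$ if $Z$ is a tangent developable. The element $w_0$ exchanges two points of $Z\cap\ell^\perp$.*

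The theorem is the combination of the last two of the following propositions. The first two are needed for the third.

**Proposition 2.2.** *For $s\in P^+$ the numbers $m_j(s)$ are integers. If $p\mid c$ and $K_p$ has no nonzero invariant element, then $p\mid m_j(s)$ for all $s\in P$.*

**Proposition 2.3.** *Some $\Delta_i$ is not a hyperplane.*

**Proposition 2.4.** *If no $\mathrm{ev}_s(D)$ is a curve, then (E) holds.*

**Proposition 2.5.** *If some $\mathrm{ev}_s(D)$ is a curve, then (S) holds.*

*Proof of Proposition 2.2.* By the Kummer sequence, a section is divisible whenever its integral class is. So $s\in P^+$ defines a section of $A^\vee$ over $\ell^\circ$, unique up to torsion sections. Hence $\mathrm{ev}_s$ maps $D/G_s$ to the quotient of $A_x^\vee$ by the torsion sections. This quotient has $H^1=\Lambda'$, so the left side of (2) is an integer for $a^u\in\Lambda'$. By Lemma 1.1, $\theta$ has rank at least $8$ on $\Lambda'$ modulo any prime. This proves the first assertion.

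If $K_p$ has no invariants, Lemma 1.1 shows that $\Lambda/p\Lambda$ has none. For $s\in P$, the map $\mathrm{ev}_s$ then lifts to a quotient of $A_x$ by a group of order prime to $p$. So the left side of (2) is $p$-integral for $a^u\in\Lambda^*$. These can be chosen with Pfaffian of $p$-adic valuation $-1$. ∎

*Proof of Proposition 2.3.* Suppose that the $\Delta_i$ form a hyperplane arrangement. Let $\sigma$ be the symplectic form and $\kappa$ a Kähler form. On $B^\circ$, the current $\Psi=f_*(\sigma\bar\sigma\kappa^4)$ is the Hodge metric up to a constant.

Let $x_1=0$ be one of the hyperplanes, and let $\delta\in\Lambda_i\otimes\mathbb C$ be an eigenvector of $g_i$. Then $\int_\delta\sigma=dF_\delta$, for a multivalued function $F_\delta$ of moderate growth that vanishes along $x_1=0$. For a suitable eigenvector, the order of vanishing is $1,\frac56,\frac34,\frac23$ in the four types.

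Complete $x_1$ to linear coordinates $x_1,\dots,x_6$ and put $v_j=x_j/x_{j+1}$. A small punctured polydisc in the $v_j$ misses the arrangement. Its commuting monodromies multiply $\delta$ by roots of unity. Thus $F_\delta$ is a series of monomials $\prod v_j^{\beta_j}$ with $\beta_j\in\varepsilon\mathbb Z$, where $\varepsilon=\frac12,\frac16,\frac14,\frac16$ respectively.

Every $\beta_j$ is positive. For $j>1$, let $v_1$ move in a fixed disc and let $v_j\to0$. The resulting discs in $B$ shrink to a point, so their $\Psi$-areas tend to zero by flatness of $f$. The Hodge norm of $\delta$ stays bounded, because $\delta$ is fixed by the unipotent part of the monodromy. Hence $\int|dF_\delta|^2\to0$ on these discs, which excludes $\beta_j\le0$.

Now expand successively in $x_1,x_2,\dots$. A nonzero coefficient at stage $j\le4$ has a power that is a homogeneous rational function of negative degree on $\{x_1=\dots=x_j=0\}$. It has a pole along a hyperplane, which we take as $x_{j+1}=0$. This produces a term with $\beta_{j+1}<\beta_j$. Every term therefore has $\beta_1\ge5\varepsilon$ and $\beta_2\ge4\varepsilon$. So all the hyperplanes have type II, and $\beta_2=\frac23$ occurs along some flat of codimension two.

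Work on a transversal slice at a general point $o$ of this flat. Let $\mathcal E$ be the span of the local monodromy orbit of $\delta$. The central loop acts on $\mathcal E$ by $e^{4\pi i/3}$. The fibre $X_o$ carries three commuting Hamiltonian fields, no nonzero combination of which has a zero. So $b_1(X_o)\ge6$, the local vanishing cycles span at most four dimensions, and $\dim\mathcal E\le2$.

For $\gamma\in\mathcal E$, let $F^0_\gamma$ be the term of degree $\frac23$ of $F_\gamma$. If these terms spanned a line, $(F_\delta^0)^6$ would be a binary quartic divisible by $x_1^5$. So they span a plane, and their differentials are generically independent.

The periods over $\overline{\mathcal E}$ have order congruent to $\frac13$ and at least $\frac23$, hence at least $\frac43$. The invariant periods are holomorphic. So the $dF_\gamma^0$ give the dominant part of $\Psi$, and positivity of $\Psi$ forces the Hermitian form on $\mathcal E$ to be definite.

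For each local $g_i$, the operator $(g_i-1)^6$ on $\mathcal E$ is an integral orthogonal projection of rank one. The trace of a product of two of them is an integer in $[0,1]$, so they commute. Then $\delta$ is a common eigenvector and $\dim\mathcal E=1$, a contradiction. ∎

*Proof of Proposition 2.4.* By hypothesis $m_2(s)>0$ for every rational $s\ne0$. Fix any nonlinear $\Delta_i$. Let $\alpha$ be a shortest vector of $P^+$ in the line or plane moved by $w_i$. Projection of $P^+$ to this subspace, followed by $1-w_i$, lands in $\mathbb Z[w_i]\alpha$. It follows that the reflection in $\alpha$ preserves $P^+$.

Let $\Phi$ be the orbit of $\alpha$ under the group generated by $G$ and this reflection. It is a simply laced root system spanning $W$, and $G$ permutes its $\nu$ irreducible components transitively. Let $\Phi_1$ be one of them, $W_1$ its span and $G_1$ its stabilizer. Put $\xi=\xi_{W_1}$.

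*Step 1. There is $0<\lambda\le1/\nu$ such that*
$$\xi(a,b)\,a'_s=\lambda\,\theta(a,b)\,h\,a'_s\qquad(s\in W_1).\tag{4}$$

By (F5), this holds up to a term $\lambda'h\big(\theta(b,a')a-\theta(a,a')b\big)_s$. Multiplying by $a'_s$ and using (2) gives $\lambda'm_2(s)=0$, so $\lambda'=0$. Contracting $\xi$ with $\theta^{-1}$ gives a nef class $\eta$ with $\int\eta h^3=5/\nu$ and $\int\eta^2h^2=25\lambda/\nu>0$. The Hodge index theorem gives $\lambda\le1/\nu$.

Take orthonormal holomorphic classes $a^1,\dots,a^j$ and set $\omega_j(s)=a_s^1\cdots a_s^j$. For the Hodge norm defined by $h^{4-j}$, we have $m_j(s)=|Gs|\,\|\omega_j(s)\|^2$. By (4), the square norm of $\omega_j$ as a symmetric tensor on $W_1$ is
$$\|\omega_j\|^2=\frac{\lambda^{j-1}}{j!\,\nu}.\tag{5}$$

*Step 2. Up to signs, $G_1$ permutes neither a rational orthogonal basis of $W_1$ nor the vertices of a rational regular simplex in $W_1$.*

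Suppose it permutes such vectors $u$. Let $(a,b)$ and $(a',b')$ be orthogonal symplectic pairs. Applying (F5) to $\sum_u\langle s,u\rangle a_ub_ua'_u$ gives
$$a_ub_ua'_u=\mu\,h\,a'_u+\zeta,$$
with $\zeta$ independent of $u$. Multiplying by $a'_u$ shows that $a'_s\zeta=0$ for all $s\in W_1$. Hence $\xi(a',b')\zeta=0$, and (4) gives $h\zeta=0$. Now multiplying by $h\,a_ub_ub'_u$ gives $\mu\,m_2(u)=0$, so $\mu=0$. Multiplying by $h^2b'_u$ then gives $m_2(u)=0$, a contradiction.

Thus $\Phi_1$ is $E_6$, $E_7$, $E_8$ or $D_4$. In the last case, $G_1$ preserves none of the three coordinate frames exchanged by triality.

*Step 3. Some root has $m_3>0$.*

By (F4), the differential of $\mathrm{ev}_s$ at a general point of $D$ is a symmetric $4\times4$ matrix $Q_s$, linear in $s$. The quartic $F(s)=\det Q_s$ on $W_1$ is nonzero by (5). Suppose that $Q_s$ has rank at most two for every root. Then $F$ is singular at every root.

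On a subsystem $D_m$, in standard coordinates, this forces
$$F=\gamma\Big(\sum x_i^4-2\sum_{i<j}x_i^2x_j^2\Big)+\text{square-free monomials}.$$
For a subsystem $D_4$, the three constants $\gamma$ attached to its frames add up to zero, and they determine $F$ on its span. The quartics in this pencil have exactly twelve singular points, apart from the three products $x_1x_2x_3x_4$ attached to the frames. Symmetric matrices of rank at most two form a variety of codimension three and degree ten. Hence $F$ restricts to a multiple of one of these three products, and one of the three constants vanishes.

If $\Phi_1=D_4$, this singles out a $G_1$-invariant frame, contrary to Step 2.

If $\Phi_1=E_6$, the subsystems $D_5$ correspond to the 27 lines $l$ of a cubic surface, and the subsystems $D_4$ to the tritangent planes. The constants add up to zero on each tritangent plane, so $\gamma_l=\langle l,v\rangle$ for some $v\in W_1\otimes\mathbb C$. Here $v\ne0$, since otherwise $F$ would vanish on 27 hyperplanes. Some fixed $\gamma_l$ vanishes at all general points of $D$. So the vectors $v$ span a proper $G_1$-invariant subspace, contrary to (F3).

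In $E_7$, the subsystems $D_6$ are the orthogonal complements of roots. Seven orthogonal roots give seven constants, which add up to zero along the lines of a Fano plane. So all the constants vanish and $F=0$. The case $E_8$ follows by restriction to the subsystems $E_7$.

*Step 4. Conclusion.*

By (4), the cubic $\omega_3$ is harmonic. The fourth moments of $D_4,E_6,E_7,E_8$ are rotation invariant, so $\omega_3|_{\Phi_1}$ is orthogonal to the linear functions. For roots of square $2$, the difference $\langle\beta,\beta'\rangle^3-\langle\beta,\beta'\rangle$ is $\pm6$ if $\beta'=\pm\beta$ and zero otherwise. So the matrix $\langle\beta,\beta'\rangle^3$ acts by $12$ on odd functions orthogonal to the linear ones. With (5), this gives
$$\sum_{\beta\in\Phi/G}m_3(\beta)=\nu\sum_{\beta\in\Phi_1}\|\omega_3(\beta)\|^2\le\frac2{\nu^2}\Big(\frac{|\alpha|^2}2\Big)^3 .$$
The left side is a positive integer, by Step 3 and Proposition 2.2. By (3), $2/|\alpha|^2$ is an integer multiple of $e_i$. Hence $\nu=e_i=1$ and $|\alpha|^2=2$. The $G$-orbit of $\rho_i$ generates the root lattice, so $\Phi\subset P$. ∎

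*Proof of Proposition 2.5.* The sections defined by $s$ pull the symplectic form back to a closed two-form on the $G$-cover of the Grassmannian (see the proof of [FWZ, Lemma 3.3]). Since $Q_s$ has rank one, this form has rank two. Its kernel is tangent to the variety of lines in a hyperplane $z^\perp\supset\ell$.

The lines of a leaf form a six dimensional family sweeping out a hypersurface, which must be a hyperplane. So $z$ is constant on the leaves and describes a surface $Z\subset B^\vee$. This surface is nondegenerate because $A_x$ is simple. In particular $d\ge4$.

The $s'\in W$ with $Q_{s'}\in\mathbb Cz^2$ form a local system on the variety of pairs $(z,\ell)$. By (F4), it is trivial along the lines of $z^\perp$ through a general point, hence along all the lines of $z^\perp$. So it descends to an open subset of $Z$. Let $\mathbb L$ be a simple summand of it. Then $W$ is a quotient of $\bigoplus_{z\in Z\cap\ell^\perp}\mathbb L_z$.

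Modulo constant objects, the Radon transform is an equivalence of categories of perverse sheaves [Br]. Apply it to $IC(Z,\mathbb L)$, and then again on a general plane of $B$. It follows that $\mathbb V$ is the nonconstant part of $IH^1(Z_b,\mathbb L)$, and that $W$ is the nonconstant part of $\bigoplus\mathbb L_z$.

*$Z$ is not a cone.* Otherwise, let a hyperplane section degenerate to $d$ rulings. Outside finitely many discs, the nearby section lies close to the vertex. On this part the monodromy acts through a finite order automorphism $\psi$ of $\mathbb L$, and $\mathbb L$ has monodromy $\psi^{-1}$ around the $d$ boundary circles on the rulings. An eigenvalue of $\psi$ other than $1$ would thus occur in $g_i$ with multiplicity at least $d-2\ge2$. This contradicts (F1), so $\psi=1$.

The $d$ circles are vanishing cycles. If $\mathbb L$ had no invariants on a ruling, they would span at least $d-1\ge3$ dimensions, again contradicting (F1). So $\mathbb L$ comes from the base of the cone and $\mathbb V$ is constant, which is absurd.

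Consequently $Z$ either has a dual hypersurface or is a tangent developable. Let $\Delta_0$ be as in assertion 3. The monodromy around its tangent lines exchanges two summands $\mathbb L_z$ and $\mathbb L_{z'}$, so $\Delta_0$ lies in the discriminant. The eigenvalues of $w_0$ on $\mathbb L_z\oplus\mathbb L_{z'}$ are stable under a change of sign. Since $w_0$ is a reflection or a plane rotation of order at least three, $\mathbb L$ has rank one. Let $S$ be a smooth model of the cover that trivializes it.

Assertion 1 follows by comparing the two Leray decompositions of the universal hyperplane section. They give $IH^1(B,\mathbb V)=H^2(S)^\epsilon$ up to $(1,1)$-classes, and $IH^2(B,\mathbb V)=H^1(S)^\epsilon(-1)$.

For assertion 2, note that $\omega_2(u_y)=0$, while (1) gives $\|\omega_2\|^2=\frac12$. So each off-diagonal entry of $\omega_2$ has square norm $1/(2d(d-1))$. The orbit of $u_y-u_{y'}$ has $d(d-1)\deg\varphi$ elements, which gives the value of $m_2$. ∎

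## 3. $c_Y=5670$

**Theorem 3.1.** *We have $c=6$ and $\chi(\alpha)=6\binom{q(\alpha)/2+5}{5}$. For every $i$, $k_i=e_i$ is prime to $3$, and the type is I or II. Moreover $r+t=16$ and $t\le8$.*

We deduce this from the following proposition, whose proof we postpone.

**Proposition 3.2.** *For every odd $p\mid c$, the monodromy acts trivially on $K_p$.*

*Proof of Theorem 3.1.* Let $c'>1$ be the odd part of $c$. Translations by invariant elements of $K$ are birational maps that fix $\operatorname{Pic}X$, so they are automorphisms. By the proposition, a Heisenberg group acts on the rank $c$ bundle $f_*M$. Hence $f_*M=R\otimes E$, where $R$ is its irreducible representation of dimension $c'$. Since $\chi(M)=6$, we get $c'=3$ and $\operatorname{rk}E\le2$.

For a prime divisor $\Theta$ of negative square, $2q(\Theta,\cdot)/q(\Theta)$ is integral [Ma]. So its class would be $M-L$. This is impossible, since $3$ divides $h^0(M-L)$. It follows that $h^0(M-L)=0$ and that $M$ is nef on a birational model $X^+$. As in Section 1, it defines a Lagrangian fibration $f^+:X^+\to\mathbb P^5$, and $h^0(M)=6$.

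Thus $h^0(E)=2$ and $h^0(E(-1))=0$. So $E$ has rank two, $\mathcal O^2\to E$ is injective, and $c=6$.

Put $N=6+\deg E$. Then $\chi(M+jL)=\frac6{5!}\big(j^5+\frac52Nj^4+\cdots\big)$. By Nieper-Wißkirchen's formula [NW], $\int\mathrm{td}^{1/2}=\frac6{5!}(N/4)^5$. Jiang proved that this number is less than $1$ [Ji], so $\deg E\le1$.

If $\deg E=1$, the cokernel of $E^\vee\to\mathcal O^2$ is a line bundle on a hyperplane. It is generated by two sections, so it is trivial. Then $E=\mathcal O\oplus\mathcal O(1)$, which we have excluded. Hence $f_*M=\mathcal O^6$, and this gives the Riemann–Roch polynomial. For this polynomial, the bound of Beckmann and Song [BS] reads $b_2\le10$. So $t\le8$.

Let $b\in\Delta_i$ be general. We have $H^0(X,M)=H^0(X_b,M)=R\otimes\mathbb C^2$. Unless $k_i=e_i$ and the type is I or II, (F1) gives $h^0(\operatorname{Sing}X_b,M)<6$. In that case a subspace $R\otimes v$ vanishes on $\operatorname{Sing}X_b$.

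Let $\Sigma$ be an eightfold swept out by these singular loci. Its fibres over $\Delta_i$ are Hamiltonian orbits, so $\sigma|_\Sigma$ is generically nondegenerate. In particular $\Sigma$ is not uniruled, and it maps birationally into $X^+$. Its image under $f^+$ lies in the Segre threefold $\mathbb P^2\times\mathbb P^1$. So $\Sigma$ is covered by isotropic subvarieties of dimension at least five, which is impossible. Thus $k_i=e_i$, and the type is I or II.

Suppose $3\mid e_i$. The invariant element $\delta/3$ of $K$ fixes the double locus of $X_b$ and rotates the rational curves, which have $M$-degree one. A lift of it to $M$ acts at the two ends of each curve by scalars whose ratio is a primitive cube root of unity. These unordered pairs of scalars are locally constant along $\Delta_i$, and they distinguish adjacent components. This contradicts the irreducibility of $f^{-1}(\Delta_i)$.

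Finally we count singular fibres, as in [Sa]. The exact sequence
$$0\to f^*\Omega_B\to T_X\to f^*T_B\to\operatorname{coker}df\to0$$
shows that $c_2(X)L^4$ is the class of the critical scheme of $f^{-1}(\ell)\to\ell$. By (F1) and $k_i=e_i$,
$$c_2(X)L^4M^4=4!\,c\sum_i\deg\Delta_i\cdot\operatorname{rk}\Lambda_i .$$
The Riemann–Roch polynomial gives $c_2(X)L^4M^4=4!\,c\cdot36$. Now (F3) yields $r+t=16$. ∎

*Proof of Proposition 3.2.* We first show that $p\nmid e_i$ for every nonlinear $\Delta_i$, and that some $s\in P$ has some $m_j(s)$ prime to $p$. In case (E) this is part of Theorem 2.1.

In case (S), the signed permutation $w_i$ moves at most three coordinates. So $\rho_i=\sum\rho_yu_y$ has at most three terms. Since four general points of $Z$ span a general $\ell^\perp$, the group $G$ is transitive on quadruples of points $y$ with distinct images. Hence $\rho_y(u_y-u_{y'})$ is a difference of two conjugates of $\rho_i$.

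By Proposition 2.2, $2\deg\varphi\cdot\rho_y^4$ is an integer, so $\rho_y^2\in\frac12\mathbb Z$. By (3), both $e_i$ and some $\rho_y^2$ are powers of two. We take $s=e_i\rho_y(u_y-u_{y'})$ for that $y$.

Proposition 2.2 now gives an invariant element $0\ne v\in K_p$. The monodromy on $K_p$ is therefore a character with values in $\mathbb Z/p$. Suppose it is nontrivial around $\Delta_i$. Then $v\in\Lambda_i\otimes\mathbb Q/\Lambda_i$, so $p\mid e_i$ and $\Delta_i$ is a hyperplane. The product of the meridians on a line is trivial, so this happens for at least two hyperplanes.

Translation by $v$ is a symplectic automorphism. It fixes the singular loci of the fibres over both hyperplanes, so its fixed locus has two disjoint components of codimension two. Resolve the corresponding transversal $A_{p-1}$ singularities of $X/\langle v\rangle$. We obtain a symplectic orbifold with disjoint exceptional prime divisors $E_1$ and $E_2$.

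Fujiki's formula holds on this orbifold [Fu]. Let $\kappa$ be the pullback of an ample class. The classes $E_1,E_2,\kappa$ are pairwise orthogonal, and $q(E_1),q(E_2)<0$. Hence $E_1^2E_2^2\kappa^6\ne0$, which contradicts disjointness. ∎

## 4. The deformation type of $Y$

The Main Theorem follows from two further propositions.

**Proposition 4.1.** *Case (E) does not occur.*

**Proposition 4.2.** *In case (S), $\varphi$ is birational onto $Z$.*

We use two consequences of the fact that $\mathfrak{so}(T)$ is simple of dimension at least ten.

(a) Every nonzero sub-Hodge structure of $H^3(X)$ has dimension at least four. Indeed, $\mathfrak{so}(T)$ acts on it and contains its Weil operator [LL].

(b) $T$ does not occur in the cohomology of an isotrivial elliptic surface. Otherwise it would lie in $H^1(C_1)\otimes H^1(C_2)$ with $C_1$ elliptic. But $T\otimes H^1(C_1)$ is irreducible with $h^{3,0}\ne0$, so it has no nonzero map to $H^1(C_2)(-1)$.

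In case (S), the element $w_0$ has even order. By Theorem 3.1, $\Delta_0$ therefore has type I. The two coordinates of $\rho_0$ have square $1/e_0^2\in\frac12\mathbb Z$, so $k_0=e_0=1$ and $\rho_0=u_y-u_{y'}$.

The variety $D/G_{u_y}$ is birational to a $\mathbb P^3$-bundle over $S_x$. Since $\rho_0$ is integral, $a\mapsto a_{u_y}$ defines a monodromy equivariant map which, by (1), satisfies
$$\iota^*:\Lambda'\to H^1(S_x,\mathbb Z),\qquad\iota^*a\cdot\iota^*b=\deg\varphi\cdot\theta(a,b).\tag{6}$$

*Proof of the Main Theorem.* Let $H=\varphi^*\mathcal O(1)$, and let $q_S$ be the irregularity of $S$. The curves $S_b$ have genus $5+q_S$. Since $p_g(S)=1$,
$$9\le r+1=d=8+2q_S-K_S\cdot H\le8+2q_S .$$
So $q_S>0$, and $q_S\ge2$ by (a). As $\chi(\mathcal O_S)\ge0$, we get $q_S=2$ and $\chi(\mathcal O_S)=0$. By the classification of surfaces and (b), $S$ is birational to an abelian surface.

Then $t=5$, so $d=12$ and $K_S\cdot H=0$. We may therefore take $S$ abelian, of Picard number one, with $H$ of type $(1,6)$. Such an $H$ is very ample. Hence $\Delta_0$ is the only component of the discriminant, and $\Lambda'=\Lambda$.

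The lattice $\ker\big(H_1(S_b,\mathbb Z)\to H_1(S,\mathbb Z)\big)$ has Pfaffian $6$. By (6) and Poincaré duality, it is isometric to $\Lambda$. So $A$ is the polarized abelian scheme with fibres $\ker(J(S_b)\to S)$.

Let $X'$ be the Albanese fibre of the moduli space of sheaves on $S$ with Mukai vector $(0,H,0)$. It is a deformation of $\mathrm{Kum}_5$ [Yo]. Over $B^\circ$ it is an $A$-torsor, and its theta line bundle $M'$ has class $\theta$ on the fibres. The $A$-equivariant isomorphisms $X_b\to X'_b$ that carry $M$ to $M'$ form a torsor under the constant group $K$.

Near a general point of $\Delta_0$, both fibrations have sections. There this torsor is the inverse image of the section $M-M'$ under $A\to A^\vee$. Both Néron models have connected fibres, and the isogeny between them is étale and surjective. So the torsor is unramified in codimension one, and it is trivial on $\mathbb P^5$. Thus $X$ and $X'$ are birational. By Huybrechts' theorem [Hu] they are deformation equivalent. ∎

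*Proof of Proposition 4.1.* By Theorem 3.1 we have $r\ge8$, so the root system is $E_8$ and $t=8$. The Riemann–Roch polynomial is not integral at odd values of $q$, so the Beauville lattice is even.

Since $k_i=e_i$, we have $(g_i-1)\Lambda^*=\Lambda_i$. Modulo torsion, $H^1(\ell,j_*\Lambda^*)$ and its Poincaré dual lattice are then both represented by the cocycles with values in $\Lambda_i$ on the meridians. So this lattice is unimodular. It contains $E_8$, hence its intersection with $T$ is unimodular of signature $(2,6)$.

Let $\beta$ lie in this intersection. Since $\pi_1(\ell^\circ)\to\pi_1(B^\circ)$ is onto, $\beta$ comes from $H^1(B^1,R^1f_*\mathbb Z)$. The obstruction to lifting it to $H^2(X,\mathbb Z)$ vanishes rationally and lies in the torsion-free group $H^3(B^1,\mathbb Z)$. So $\beta$ is integral on $X$ modulo $\mathbb QL$.

Fujiki's formula gives $\beta^2L^4M^4=4!\,c\,q(\beta)$. This says that the form induced by $\theta$ on $T$ is $q$. We have found an even unimodular lattice of signature $(2,6)$, which is impossible. ∎

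*Proof of Proposition 4.2.* Suppose $\deg\varphi=2$, and let $\sigma_S$ span $H^{2,0}(S)^-$.

*Case 1: $H^1(S)^-=0$.* By adjunction and Kawamata–Viehweg vanishing, $H^0(K_S+H)^-$ has dimension six. So it equals $\sigma_S\cdot H^0(B^\vee,\mathcal O(1))$.

Let $C=S_b/\tau$, and let $\mathcal N$ be the line bundle on $C$ that defines the double cover. The system $|K_C+\mathcal N|$ induces $\varphi$ on $C$, so it is birational. If it had a base point $y$, then $y-\mathcal N$ would be effective. The curve $C$ would be hyperelliptic and the moving part would lie in $|K_C|$, a contradiction.

So $\sigma_S$ vanishes only on curves contracted by $\varphi$, and $S$ is birational to a K3 or an abelian surface. An anti-symplectic involution of an abelian surface has an anti-invariant one-form. Hence $S$ is birational to a K3 surface, and it is simply connected.

By Lemma 1.1 and Theorem 3.1, $\Lambda'$ has index prime to $3$ in $\Lambda$. The dual of (6) therefore gives an invariant homomorphism $\psi:H_1(S_b,\mathbb Z)\to K_3$. It is nonzero, since otherwise (6) would make $\theta$ integral at $3$ on $\Lambda^*$.

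Consider a singular member of a general pencil. The kernel of specialization on $H_1$ is the saturation of the image of $g-1$, where $g$ is the local monodromy. The map $\psi$ kills it because $3\nmid e_i$. So $\psi$ extends over every member of the pencil. The base points give sections, so $\psi$ defines a nonzero class in $H^1(S,K_3)$. This is a contradiction.

*Case 2: $H^1(S)^-\ne0$.* Then $H^3(X)\ne0$. The form $\int\alpha\beta\bar\beta(\sigma\bar\sigma)^3$ on $\beta\in H^{2,1}(X)$ is nonzero when $\alpha$ is a Kähler class. It is linear in $\alpha$ and equivariant under $\mathrm{Spin}(H^{1,1})$ [LL]. So it is also nonzero for $\alpha=L$.

The rational curves ruling $f^{-1}(\Delta_0)$ have degree one for the relatively ample class $M$, so they cannot break. This divisor is therefore the birational image of a $\mathbb P^1$-bundle $\pi$ over a smooth projective eightfold $Q$. If $\pi_*\beta=0$, then $\beta$ and $\sigma$ are pulled back from $Q$, and $\int L\beta\bar\beta(\sigma\bar\sigma)^3=0$. Hence $\pi_*:H^3(X)\to H^1(Q)$ is nonzero.

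By (F2), $\beta$ vanishes on the smooth fibres. The cohomology of an irreducible nodal fibre injects into that of a nearby fibre, by the local invariant cycle theorem and a count of Betti numbers as in [Ra]. So $\pi_*\beta$ vanishes on the general fibre of $Q\to\Delta_0$, and it comes from a resolution of $\Delta_0$. Thus $H^1(S)^+$ contains a nonzero quotient $\mathcal H$ of $H^3(X)(1)$.

Choose $0\ne\omega^-\in H^{1,0}(S)^-$. By (a), and since $h^{2,0}(S)^-=1$, there is $0\ne\omega^+\in\mathcal H^{1,0}$ with $\omega^+\wedge\omega^-=0$. By the Castelnuovo–de Franchis theorem, both forms come from a $\tau$-equivariant fibration $S\to\Gamma$. The involution is nontrivial on $\Gamma$, and by (a) the curve $\Gamma'=\Gamma/\tau$ has genus $g'\ge2$.

Let $\gamma\ge1$ be the genus of the fibres of $S\to\Gamma$. The anti-invariant direct image $\mathcal F$ of $\omega_{S/\Gamma'}$ has rank $\gamma$, and it has nonnegative degree by Fujita's theorem. Then
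$$1=h^0(K_{\Gamma'}\otimes\mathcal F)\ge\deg\mathcal F+\gamma(g'-1).$$
So $\gamma=1$ and $\deg\mathcal F=0$. Hence $S\to\Gamma$ is an isotrivial elliptic fibration, contrary to (b). ∎
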